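\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\Hev}{H^{\mathrm{ev}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
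\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The rational twists of the Burkhardt quartic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14G05, 14J45, 11G18, 14N35}
\keywords{Burkhardt quartic, Twists, Rationality, Level structure, Quantum cohomology}

\begin{abstract}
We determine the rational twists of the Burkhardt quartic threefold over every field of characteristic $0$. A twist is rational if and only if its desingularization has a rational point and the Galois group acts on its $40$ planes through a subgroup of one of six dihedral subgroups of $W(E_6)$. This answers a question of Bruin and Nasserden. We deduce that the $S_6$-symmetric model is not rational over $\QQ$ or $\RR$, and we decide for which mod $3$ Galois representations the moduli space of Abelian surfaces with that $3$-torsion is rational.
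\end{abstract}
\maketitle

\section{Introduction and results}
We study the \emph{twists} of the Burkhardt quartic
\[B\colon f:=y_0(y_0^3+y_1^3+y_2^3+y_3^3+y_4^3)+3y_1y_2y_3y_4=0,\]
that is, the varieties over a field $k$ that become isomorphic to $B$ over $\kbar$. Up to birational equivalence they include the moduli spaces $\sA_2(\bar\rho)$ of principally polarized Abelian surfaces with prescribed $3$-torsion $\bar\rho$. All twists are rational over $\kbar$, by Todd \cite{Todd} and Baker \cite{Baker}. Over $k$ the following is known.
\begin{enumerate}
\item Bruin and Nasserden \cite{BN} prove that $B$ itself is rational whenever the characteristic is not $3$. They ask which twists are rational over $\QQ$, and leave this open in particular for the classical model
\[B'\colon \sigma_1(x_1,\ldots,x_6)=\sigma_4(x_1,\ldots,x_6)=0,\]
given by elementary symmetric functions.
\item Calegari and Chidambaram \cite{CC} show that the Picard lattice obstructs the rationality of $\sA_2(\bar\rho)$ for $90$ of the $116$ conjugacy classes of subgroups of $\PSp_4(\FF_3)$. Baker's construction gives rationality for three classes. They leave open the other $23$, and also whether rationality depends only on the image of $\bar\rho$.
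\item Bruin and Filatov \cite{BF} show that twists are again quartics in $\PP^4$, and give one whose desingularization has no rational point. Cheltsov, Tschinkel and Zhang \cite{CTZ} study the parallel problem of linearizing group actions on $B$.
\end{enumerate}

We give a necessary and sufficient condition for a twist to be rational, over any field of characteristic $0$. The Picard lattice is not enough for this. The further obstruction comes from quantum cohomology, following the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blow-up theorem \cite{Iritani}. We use a simplified form of that theory, close to Cai's \cite{Cai} and to the work of Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} on complex conic bundles. In the other direction, the hardest rational twists turn out to be birational to singular Fano threefolds of degrees $28$ and $12$, to which we specialize results of Kuznetsov and Prokhorov \cite{KP1,KP2}.

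The precise statements are in Section~\ref{S:results}. After some preparation in Sections~\ref{S:basic} and~\ref{S:groups}, we prove irrationality in Sections~\ref{S:conic}--\ref{S:obstruction} and rationality in Section~\ref{S:param}.

\section{Statement of results}\label{S:results}
Throughout, $k$ has characteristic $0$ and $\Gamma=\Gal(\kbar/k)$. Let $\zeta$ be a primitive cube root of unity and $E=\QQ(\zeta)$. The geometric automorphism group of $B$ is $W^+=\PSp_4(\FF_3)$, and it is defined over $E$. Together with conjugation on $E$ it generates a group
\[W\simeq\PGSp_4(\FF_3)\simeq W(E_6)\]
of semilinear automorphisms of $B_E$. A twist $X$ over $k$ is described by a homomorphism $\rho\colon\Gamma\to W$ whose sign is the mod $3$ cyclotomic character. Its image $H_X$ is well defined up to conjugacy in $W$. It is the group through which $\Gamma$ permutes the $40$ planes on $X$. We write $\tilde X$ for the blow-up of the $45$ nodes of $X$.

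As usual, the \emph{type} of an element of $W$ is a root subsystem of which it is a Coxeter element. The involutions have types $A_1,2A_1,3A_1,4A_1$, with $36,270,540,45$ conjugates. The elements of order $3$ have types $A_2,2A_2,3A_2$, with $240,480,80$ conjugates. In the subgroup $W(D_5)$ of signed permutations we put
\[\begin{gathered}
m=(123),\quad s=(23),\quad s'=s\cdot\diag(1,-1,-1,1,1),\quad t=(45),\\
c=\diag(-1,-1,-1,-1,1),\quad z=(ct)^2=\diag(1,1,1,-1,-1).
\end{gathered}\]
We consider six dihedral subgroups of $W$, indexed by their orders. Four of them are
\[H_6=\langle m,sz\rangle,\quad H_8=\langle sc,s't\rangle,\quad H_8'=\langle sc,ss't\rangle,\quad H_{24}=\langle m,sc,st\rangle.\]
The other two, $H_{10}$ and $H_{18}$, are the dihedral groups of orders $10$ and $18$ that are not contained in $W^+$. Each of these is unique up to conjugacy.

\begin{dfn}\label{D:forbidden}
A subgroup of $W$ is \emph{forbidden} if it is
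\begin{enumerate}
\item generated by an element of type $A_1$, $4A_1$ or $2A_2$, or
\item the normal four-group of a reflection subgroup $W(A_3)\simeq S_4$, or
\item a subgroup of $W^+$ that is dihedral of order $10$ or dicyclic of order $12$.
\end{enumerate}
\end{dfn}

\begin{theorem}\label{T:main}
Let $X$ be a twist of $B$ over a field $k$ of characteristic $0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is rational over $k$.
\item[(b)] $\tilde X(k)\neq\emptyset$ and $H_X$ has no forbidden subgroup.
\item[(c)] $\tilde X(k)\neq\emptyset$ and $H_X$ is conjugate to a subgroup of $H_6$, $H_8$, $H_8'$, $H_{10}$, $H_{18}$ or $H_{24}$.
\end{enumerate}
For subgroups of $H_6$, $H_{10}$ and $H_{18}$ the condition $\tilde X(k)\neq\emptyset$ holds automatically.
\end{theorem}

In general the condition on rational points cannot be dropped, see Remark~\ref{R:points}. The case $k=\QQ$ answers the question from \cite{BN}. For the twist singled out there we find the following.

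\begin{cor}\label{C:symmetric}
The quartic $B'$ is rational over $k$ if and only if $\zeta\in k$. In particular it is not rational over $\QQ$ or over $\RR$.
\end{cor}

The cases left open in \cite{CC} are settled as well.

\begin{cor}\label{C:moduli}
Let $\bar\rho\colon\Gal(\overline\QQ/\QQ)\to\GSp_4(\FF_3)$ have cyclotomic similitude character. Then $\sA_2(\bar\rho)$ is rational over $\QQ$ if and only if the image of $\bar\rho$ in $\PGSp_4(\FF_3)$ is conjugate to a subgroup of one of the six groups above. In particular, rationality depends only on the image of $\bar\rho$.
\end{cor}

We make no claim about positive characteristic, and we do not determine which of the irrational twists are stably rational.

\section{Some basic properties of the planes and nodes}\label{S:basic}
We work over $\kbar$ and refer to \cite{Baker} and \cite[\S\S3--4]{BN} for the following facts. The quartic contains $40$ planes, the \emph{$j$-planes}. There are $40$ hyperplanes, the \emph{Steiner primes}, that cut out four $j$-planes each, and every $j$-plane lies in four of them. We call two $j$-planes \emph{adjacent} if they lie in a common Steiner prime. They then meet in a line. Otherwise they meet only in a node. The eight $j$-planes through a node form two quadruples, one for each ruling of the tangent cone, and two of them are adjacent exactly if they belong to different quadruples. The local class group of the node is $\ZZ$, and the planes in the two quadruples have local classes $1$ and $-1$.

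Let $h$ be the hyperplane class. A general hyperplane section $\Sigma$ is a smooth K3 surface, on which the $j$-planes cut out lines. We write $(D,D')$ for the intersection number of two Weil divisors on $\Sigma$. For $j$-planes $J\neq J'$ we have $(h,J)=1$ and $(J,J)=-2$, and $(J,J')$ is $1$ if they are adjacent and $0$ if not.

By \cite{HW} (see also \cite[\S2.1]{CC}) we have $H^3(\tilde B)=0$, and $\Pic\tilde B$ has rank $61$ and is generated by the $j$-planes and the exceptional divisors. So $\Cl B$ has rank $16$.

\subsection{The monomial model}\label{S:monomial}
Let $\kappa_0\in W$ be the conjugation that fixes the $y_i$. The group $S_4$ permutes $y_1,\ldots,y_4$, and $N=\{n\in\FF_3^4:\sum n_i=0\}$ acts by $y_i\mapsto\zeta^{n_i}y_i$. We put $n_*=(1,1,-1,-1)$. The nodes are the $27$ points $(-1:\zeta^{n_1}:\cdots:\zeta^{n_4})$ with $n\in N$, and the $18$ points with $y_i^3+y_j^3=0$ for some $1\leq i<j\leq4$ and all other coordinates zero. The $j$-planes are the four planes $y_0=y_i=0$ and the $36$ planes
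\[y_0+\zeta^{n_i}y_i=\sum_{j\neq 0,i}\zeta^{n_j}y_j=0,\qquad 1\leq i\leq 4,\ n\in N.\]
We denote the latter by $(i;a,b)$, where $a=n_i$, and $b=n_3-n_4$ if $i\leq2$ and $b=n_1-n_2$ if $i\geq3$. Two of them with the same $i$ are adjacent if they have the same $a$. Two with different $i$ are adjacent if they can be given by the same $n$.

\subsection{The symmetric model}\label{S:symmetric}
We identify $B'_E$ with $B_E$ and let $\kappa\in W$ be the conjugation that fixes the $x_i$. The nodes are the permutations of $(1:-1:0:0:0:0)$, which we write as $e_i-e_j$, and of $(1:1:\zeta:\zeta:\zeta^2:\zeta^2)$. The $j$-planes are
\[[ijk]\colon x_j=\zeta x_i,\quad x_k=\zeta^2x_i,\]
indexed by cyclically ordered triples. Two of them are adjacent if they share an ordered pair of consecutive indices, or if their index sets are equal or complementary. For $I=\{i,j,k\}$ we put $Q_I=[ijk]+[ikj]$. Its two planes are interchanged by $\kappa$.

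Since $\kappa$ commutes with $S_6$, it has type $A_1$. It fixes no plane, whereas $\kappa_0$ does, so $\kappa_0$ has type $3A_1$. The centralizer of $\kappa$ is $S_6\times\langle\kappa\rangle=W(A_5)\times\langle\kappa\rangle$, and multiplying odd permutations by $\kappa$ gives an isomorphism $S_6\to W(A_5)$. A transposition is one of the $45$ complex reflections of $\PP^4$ in $W^+$, so it has type $4A_1$. Hence the isomorphism is the outer one. It follows that a product of two disjoint $3$-cycles has type $A_2$, and that a $4$-cycle times $\kappa$ has type $A_3$.

Write the pairs $(x_5,x_6),(x_1,x_2),(x_3,x_4)$ as $\zeta^ju+\zeta^{-j}v\pm w_j$ for $j=0,1,2$, and put $l_i=\sum_j\zeta^{ij}w_j^2$. Then $\sigma_4=9u^2v^2-3u^2l_2-3v^2l_1+\sum_{i<j}w_i^2w_j^2$, so $B'$ is given by either of the equations
\begin{gather}
(3u^2-l_1)(3v^2-l_2)=\prod_{\pm,\pm}(w_0\pm w_1\pm w_2),\label{E:elliptic}\\
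l_0^2+108u^2v^2=(l_1+9u^2)(l_2+9v^2).\label{E:dP4}
\end{gather}

\section{Subgroups of $W(E_6)$}\label{S:groups}

\begin{prop}\label{P:groups}
A subgroup $H\subset W$ without forbidden subgroups is conjugate to a subgroup of $H_6$, $H_8$, $H_8'$, $H_{10}$, $H_{18}$ or $H_{24}$.
\end{prop}
\begin{proof}
The table in \cite[\S3]{CC} lists the $116$ classes of subgroups of $W^+$ together with their maximal subgroups. The forbidden ones have numbers $2,6,10,25,39$, and the classes containing none of these have numbers $1,3,4,5,7,12,13,18,20,24,41$. So $H^+=H\cap W^+$ is a $2$-group, or an extension of a $2$-group by a group of order $3$ and type $A_2$, or cyclic of order $5$ or $9$, or of order $3$ and type $3A_2$. We use the normalizers given in \cite{Atlas}.

If $H^+=C_5$, its normalizer is $(C_5\rtimes C_4)\times W(A_1)$. As $H$ contains no reflection, $H\subset H_{10}$. If $H^+=C_9$, its normalizer is $C_9\rtimes C_6$ with faithful action, so $H\subset H_{18}$. If $H^+$ has type $3A_2$, its normalizer is $3^{1+2}\rtimes\GL_2(\FF_3)$, with even part $3^{1+2}\rtimes\SL_2(\FF_3)$. The odd involutions in it are all conjugate, so again $H$ is conjugate into $H_{18}$. If $H^+=1$, then $H$ is conjugate into $\langle sz\rangle$.

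Suppose $H^+$ is a nontrivial $2$-group. It contains an involution that is central in $H$, which we may take to be $z$. The centralizer of $z$ has order $192$, so it is $W(D_3)\times\langle c,t\rangle$, where $W(D_3)\simeq S_4$ acts on the first three coordinates. If $g\in W(D_3)$ is an involution, then $g$ has type $A_1$ or $gz$ has type $4A_1$. So $H\cap W(D_3)=1$, and $H$ is the graph of a homomorphism $\phi\colon P\to S_4$, with $z\in P\subset\langle c,t\rangle$ and $\phi(z)=1$. If $t\in P$ then $\phi(t)\neq1$. If $c\in P$ then $\phi(c)$ is a transposition, because $c$ has type $4A_1$ and $\langle ss'c,z\rangle$ is a forbidden four-group.

We can extend $\phi$ to $\langle c,t\rangle$ while keeping these two properties. For $P=\langle z\rangle$ take $\phi(c)=\phi(t)=s$, and for $P=\langle c,z\rangle$ take $\phi(t)=\phi(c)$. For $P=\langle t,z\rangle$ take for $\phi(c)$ a transposition commuting with $\phi(t)$. For $P=\langle ct\rangle$ take one that commutes with $\phi(ct)$ and differs from it. After conjugation we have $\phi(c)=s$ and $\phi(t)\in\{s,s',ss'\}$, so $H$ lies in $H_{24}$, $H_8$ or $H_8'$.

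Finally suppose $H=\langle m\rangle\rtimes T$ for a $2$-group $T$. The normalizer of $\langle m\rangle$ has order $432$, so we may assume $T\subset\langle s\rangle\times\langle c,t\rangle$. Since $s\notin T$, the group $T$ is the graph of some $\phi\colon P\to\langle s\rangle$, and $\phi$ is nontrivial on every involution of $P$ other than $z$. If there are such involutions, they generate $P$ and $H\subset H_{24}$. Otherwise $P\subset\langle ct\rangle$. Then $H\subset H_{24}$ if $\phi$ is trivial. If not, $H$ is $H_6$ or $\langle m,sct\rangle$, and the latter is a forbidden dicyclic group.
\end{proof}

\section{Conic bundle models}\label{S:conic}
The group $G_{60}=\PSL_2(\FF_5)\subset S_6$ has two orbits on triples, which are interchanged by taking complements. We may take one of them to be
\[\sI=\{123,134,145,156,126,235,346,245,356,246\}.\]
Joining triples that share two indices gives the Petersen graph. We can therefore label the ten lines $\ell_I$ on the split quintic del Pezzo surface $S$ by $I\in\sI$, in such a way that $(Q_I,Q_{I'})=2\,\ell_I\cdot\ell_{I'}$. Over $\CC$ the following conic bundle is due to Cheltsov, Kuznetsov and Shramov \cite{CKS}. We construct it in a way that shows the Galois action.

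\begin{lemma}\label{L:dP5}
There are a small modification $Y\to B'$ and a morphism $\pi\colon Y\to S$, equivariant for $G_{60}\times\langle\kappa\rangle$, that is a conic bundle away from finitely many points of $S$. Its discriminant is $\sum\ell_I$, and $\pi^*\ell_I=Q_I$. The other $20$ planes are rational sections.
\end{lemma}
\begin{proof}
Every pair $ij$ lies in two triples $I,I'\in\sI$, and we put $F_{ij}=Q_I+Q_{I'}$. The function
\[\frac{x_1^2+x_1x_2+x_2^2}{(x_1+x_2+x_4)(x_1+x_2+x_5)}\]
has divisor $F_{12}-F_{36}$, and similarly $F_{36}\sim F_{45}$. These three divisors restrict to fibers of an elliptic fibration on $\Sigma$. Since $F_{12}-h$ is not effective, they span a pencil, and its base points are nodes. By symmetry we get five pencils, corresponding to the five pencils of conics on $S$.

The latter are given by functions $\phi_1$, $\phi_2$, $\phi_1/\phi_2$, $(1-\phi_1)/(1-\phi_2)$ and the quotient of the last two, each with reducible fibers over $0,1,\infty$. Choose functions $f_1,f_2$ on $B'$ whose fibers over $0,1,\infty$ correspond to those of $\phi_1,\phi_2$. Comparing divisors, we see that the same expressions in $f_1,f_2$ define the other three pencils on $B'$. In each of them the third divisor $F_{ij}$ lies over $1$, as one sees on its component where $f_1=f_2\in\{0,1,\infty\}$. So the five pencils define an equivariant map $B'\dashrightarrow S\subset(\PP^1)^5$ that pulls back $\ell_I+\ell_{I'}$ to $Q_I+Q_{I'}$ for every edge of the graph. Since the graph has odd cycles, it pulls back $\ell_I$ to $Q_I$.

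Let $Y$ be the normalized graph of this map. The general fiber has degree $(F_{12},F_{13})=2$. If $Y\to B'$ were not small, the general fiber would contain a $G_{60}$-orbit of nodes, and such an orbit spans $\PP^4$. So $Y$ has at most nodes and $-K_Y=h$ is $\pi$-ample. Thus $\pi$ is a conic bundle away from finitely many points. Its discriminant $\Delta$ contains the $\ell_I$. The formula $\pi_*K_Y^2\equiv-4K_S-\Delta$ \cite[Lemma~3.11]{ProConic} gives $\Delta\cdot\ell_I=2$, so $\Delta\equiv-2K_S\equiv\sum\ell_I$ and there are no other components. Finally, $Q_I+Q_{I^c}\sim h$ shows that each of the two conjugate planes in $Q_{I^c}$ has degree $1$ on the fibers.
\end{proof}

\begin{prop}\label{P:model}
Suppose $H_X$ is generated by an element of type $A_1$ or $4A_1$, or is a dihedral subgroup of order $10$ of $W^+$. Then $X$ is birational to a smooth projective conic bundle $Z\to T$ over a smooth geometrically rational surface, with smooth discriminant $\Delta\equiv-2K_T$. Moreover $H^3(Z_{\kbar})=0$, and $(\Pic Z_{\kbar})^\Gamma\otimes\QQ$ is spanned by $K_Z$ and classes from $T$.
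\end{prop}
\begin{proof}
We first find $T$ and a conic over $k(T)$ with function field $k(X)$, whose Brauer class $\alpha$ ramifies exactly along a smooth curve $\Delta\equiv-2K_T$ with rational geometric components.

For type $A_1$ and for the dihedral group we may assume $H_X=\langle\kappa\rangle$ or $H_X\subset G_{60}$, and we twist Lemma~\ref{L:dP5} by $\rho$. The stabilizer in $H_X$ of each line $\ell_I$ has order $2$ and interchanges the planes of $Q_I$. So $\alpha$ ramifies along all ten lines and is unramified on their complement $U$. Let $T$ be the blow-up of the $15$ points where the lines cross. We claim that $\alpha$ is unramified along the exceptional curves.

Since $\alpha$ is geometrically trivial and $\Pic U_{\kbar}=0$, it comes from $H^2(\Gamma,\kbar[U]^\times)$. Its residue along a curve $C$ with stabilizer $\Gamma_C$ is its image under $\ord_C$ in $H^2(\Gamma_C,\ZZ)=\Hom(\Gamma_C,\QQ/\ZZ)$. For the exceptional curve over $\ell\cap\ell'$ we have $\ord_C=\ord_\ell+\ord_{\ell'}$ on $\kbar[U]^\times$, and $\rho(\Gamma_C)$ has order at most $2$. If $\Gamma_C$ preserves $\ell$, the residue is twice a quadratic character. If not, it is the corestriction of the residue along $\ell$ restricted to $\ker\rho$. In both cases it vanishes.

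For type $4A_1$ we have $\zeta\in k$, and $X$ is obtained from $B$ by writing $y_1+y_2=u$ and $y_1-y_2=\sqrt d\,r$ for a nonsquare $d$. The birational substitution
$(y_0,y_3,y_4,u)=(-y,-by,x+y,ax+by)$
turns $4f/xy=0$ into the conic
\[3d(b-a)r^2=(4+a^3+3a^2b)x^2+6(2+a^2b+ab^2)xy+3(4+b^3+3ab^2)y^2\]
over $k(a,b)$. The right hand side has discriminant $-48(1+a^3)(1+b^3)$. For $d=1$ the conic has a point, because the plane $y_0+y_1=\zeta y_2+\zeta^2y_3+y_4=0$ maps birationally to the $(a,b)$-plane. Therefore $\alpha=(d,(1+a^3)(1+b^3))$. This class ramifies along eight lines of $\PP^1\times\PP^1$, and we let $T$ be the blow-up of their $16$ crossing points.

In both cases we now apply the usual construction \cite{AM}. At each codimension $1$ point of $T$, choose an integral model of the conic whose discriminant has valuation $1$ along $\Delta$ and $0$ elsewhere. Glue these and take the reflexive hull of the underlying rank $3$ sheaf, which is locally free. This gives a conic bundle $Z\to T$ with discriminant $\Delta$, and $Z$ is smooth because $\Delta$ is. Over each geometric component of $\Delta$ lie two surfaces. Contracting one of each pair gives a $\PP^1$-bundle over $T_{\kbar}$, so $H^3(Z_{\kbar})=0$. Since $\alpha$ ramifies, each pair is interchanged by some element of $\Gamma$, which gives the last claim.
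\end{proof}

\section{An obstruction to rationality}\label{S:obstruction}

\subsection{Galois invariant quantum cohomology}
In this section we assume $\kbar\subset\CC$. Let $Z$ be a smooth projective geometrically rational threefold over $k$. Its even cohomology $\Hev(Z)=\Hev(Z(\CC),\CC)$ is spanned by cycles defined over $\kbar$. So $\Gamma$ acts $\CC$-linearly on it, through a finite quotient. The action preserves Gromov--Witten invariants, since these are defined algebraically. The same holds for smooth curves and finite schemes.

We consider the big quantum product $\circ_\tau$ on $\Hev(Z)$, where $\tau$ is a formal parameter in the invariant part $\Hev(Z)^\Gamma$. We identify Novikov monomials $Q^d$ and $Q^{d'}$ if $d$ and $d'$ agree on $H^2(Z)^\Gamma$. This gives a commutative algebra over a domain of formal series.

\begin{dfn}
We write $\nu(Z)$ for the dimension of the nilradical of this algebra over the fraction field, which is the corank of its trace form. We write $j(Z)$ for the number of indecomposable factors of the principally polarized intermediate Jacobian of $Z_\CC$.
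\end{dfn}

The following is a variant of the invariants of \cite{KKPY}, where Galois actions are treated in general.

\begin{prop}\label{P:invariant}
The integer $\nu(Z)-j(Z)$ is a $k$-birational invariant. It is zero if $Z$ is rational over $k$.
\end{prop}
\begin{proof}
It vanishes for $\PP^3$. By weak factorization over $k$ \cite{AKMW}, it suffices to consider the blow-up $Z'\to Z$ of a smooth $k$-subvariety $C$ of codimension $r\in\{2,3\}$.

Iritani \cite[Theorems~1.1 and~5.18, Corollary~1.2]{Iritani} proves the following. The Novikov rings of $Z$ and $Z'$ embed in a graded completion $\Lambda=\CC((q^{-1/(r-1)}))[[Q]]$, and that of $C$ maps to it, with monomials going to monomials. Over $\Lambda$ there is an invertible formal change of variables $\tau'\mapsto(\tau,\varsigma_0,\ldots,\varsigma_{r-2})$ whose differential is a ring isomorphism
\[(H^*(Z'),\circ_{\tau'})\simeq(H^*(Z),\circ_\tau)\times\prod_{i=0}^{r-2}(H^*(C),\circ_{\varsigma_i}).\]
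It preserves parity \cite[\S2]{Notes}, and $C$ need not be connected, see \cite[\S5]{Fay}.

This change of variables is determined uniquely, through a Birkhoff factorization, by the Gromov--Witten invariants of $Z$ and $C$ and by explicit initial conditions. The latter involve only pull-backs, push-forwards and Chern classes of the normal bundle of $C$. This is how equivariance for the Hodge group is proved in \cite[Proposition~8, Lemma~10]{Notes}. All these data commute with $\Gamma$, so the change of variables does too. It therefore restricts to an invertible change of variables between the invariant even parts.

The new parameter $\tau$ is centered at a point of $\Hev(Z)^\Gamma\otimes\Lambda$ rather than at $0$. This does not affect the rank of the trace form. Indeed, in any minor the coefficient of $Q^d$ is $e^{\tau\cdot d}$ times a polynomial in $\tau$, and a translate of a nonzero polynomial is nonzero.

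Points and rational curves have reduced quantum cohomology, while the even quantum cohomology of a curve of positive genus is $\CC[x]/(x^2)$. So $\nu(Z')-\nu(Z)$ is the number of geometric components of $C$ of positive genus. By Clemens and Griffiths \cite{CG} this is also $j(Z')-j(Z)$.
\end{proof}

\subsection{Conic bundles}
For standard conic bundles over $\CC$, a stronger form of the next result is proved in \cite{CKPZ}. Our conic bundles have sections over $\kbar$, so that theorem does not apply to them. The first half of our proof is the computation of \cite[\S3.2]{CKPZ}, carried out on the invariant part. For the second half we use a trace argument.

\begin{prop}\label{P:nilpotent}
For $\pi\colon Z\to T$ as in Proposition~\ref{P:model} we have $\nu(Z)>0$.
\end{prop}
\begin{proof}
It suffices to show that the subalgebra $A=\Hev(Z)^\Gamma$ has a degenerate trace form. Let $R=\Hev(T)^\Gamma$, let $o\in R$ be the class of a point, and let $\eta=-K_{Z/T}$. By Poincar\'e duality $A=R\oplus\eta R$. From $\pi_*\eta=2$ and $\pi_*\eta^2=-\Delta$ we get $\eta^2=-\frac12\Delta\eta+b_0o$ for a constant $b_0$.

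By the divisor equation we may omit the divisor part of $\tau$, and write
\[\tau=t+\eta M+a\,o+b\,\eta o,\qquad M\in H^2(T)^\Gamma.\]
We write the Novikov monomial of $d$ as $Q^\beta p^{\eta\cdot d}$, where $\beta=\pi_*d$. A curve of class $\beta$ passes through a bounded number of general points of $T$, which bounds the number of insertions of $o$ and $\eta o$. So the structure constants lie in
\[\sR=\sR_0[[Q]],\quad\text{where }\sR_0=\CC[p^{\pm1}][[M]][t,a,b].\]
Each $x\in A\otimes\sR$ defines a derivation $\partial_x$ of $\sR$, linearly in $x$. A divisor class multiplies the monomial of $d$ by its degree on $d$, and the other classes act as partial derivatives. The Euler field is
$\sE=\eta-K_T+t-\eta M-a\,o-2b\,\eta o$.

We first compute modulo $Q$, where only curves in fibers contribute. Suppose such a curve has anticanonical degree $n$. The classes $\eta M,o,\eta o$ contribute $1,1,2$ to the dimension constraint, whose total must be $n$. They are divisible by classes from $T$ of codimensions $1,2,2$, whose total is at most $2$. So $n\leq2$. For $n=1$ the curves are the lines in singular fibers, which are unobstructed and sweep out $\pi^*\Delta$. For $n=2$ the insertions restrict the count to one general fiber. The quantum part of the potential is thus
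\[2p\,(\Delta\cdot M)+2p^2(b+M\cdot M).\]
It follows that modulo $Q$ the product is $R$-bilinear. With $P=p\exp(M+b\,o)$ we find $\eta\circ\eta=\eta^2+4P^2+P\Delta$, that is,
\[(\eta-2P)\circ(\eta+2P+\tfrac12\Delta)=b_0o.\]
The two roots of this equation in $R\otimes\sR_0$ differ by a unit. Let $e$ be the idempotent on whose factor $\eta=-2P-\frac12\Delta-\frac{b_0}{4p}o$. It lifts uniquely to an idempotent of $A\otimes\sR$. Substituting for $\eta$, we get modulo $Q$
\begin{equation}\label{E:euler}
e\circ\sE=e\circ\bigl(t-2p-(K_T+\tfrac12\Delta)+g\,o\bigr),\qquad
e\circ o=\tfrac12o-\tfrac1{4p}\eta o,
\end{equation}
where $g=2pb-a+p\,M\cdot M+\frac12\Delta\cdot M-\frac{b_0}{4p}$. Recall that $K_T+\frac12\Delta=0$.

Now we work over $\sR$. Write $C_x$ for multiplication by $x$ on $A\otimes\sR$, and put $\Tr x=\Tr C_x$. Homogeneity of the potential gives $\partial_xC_\sE=C_x+[C_x,\mu]$, where $\mu$ multiplies $H^{2i}$ by $i$. The operator $\partial_xC_e$ is off-diagonal with respect to the projector $C_e$, and $C_x$ commutes with $C_e$ and $C_\sE$. Hence
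\[\partial_x\Tr(e\circ\sE^{\circ i})=i\Tr(e\circ\sE^{\circ(i-1)}\circ x).\]
Put $\lambda=\Tr(e\circ\sE)/\Tr e$, and let $\xi=e\circ(\sE-\lambda)$ and $\sigma=\Tr(\xi\circ\xi)$. The cases $i=1,2$ give
\begin{equation}\label{E:sigma}
\partial_x\sigma=2\Tr(\xi\circ x)\quad\text{for all }x,\qquad\text{and so}\quad\partial_\xi\sigma=2\sigma.
\end{equation}

By \eqref{E:euler} we have $\xi\equiv g(\frac12o-\frac1{4p}\eta o)$ modulo $Q$. The corresponding derivation is $g\partial$, where $\partial=\frac12\partial/\partial a-\frac1{4p}\partial/\partial b$ satisfies $\partial g=-1$. Suppose $\sigma\neq0$, and let $\sigma_\beta Q^\beta$ be a term of $\sigma$ with $\beta$ of least degree. Then $g\partial\sigma_\beta=2\sigma_\beta$. But $\sR_0$ is a polynomial ring in $g$ over $\ker\partial$, so the eigenvalues of $g\partial$ on $\sR_0$ are $0,-1,-2,\ldots$. Therefore $\sigma=0$. By \eqref{E:sigma}, the nonzero element $\xi$ lies in the kernel of the trace form.
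\end{proof}

\subsection{The forbidden subgroups}
We now allow $k$ to be any field of characteristic $0$.

\begin{theorem}\label{T:irrational}
If $H_X$ has a forbidden subgroup, then $X$ is not rational over $k$.
\end{theorem}
\begin{proof}
Suppose $X$ is rational. After a finite extension of $k$ we may assume that $H_X$ itself is forbidden. The splitting field of $\rho$ and the parametrization descend to a finitely generated subfield, with the same Galois group. So we may assume $\kbar\subset\CC$.

The lattice $M=\Pic\tilde X_{\kbar}$ is a stably permutation module, so $H^1(H_X,M)=H^1(H_X,M^\vee)=0$. By \cite[\S3, classes 6 and 10]{CC}, the first group is $\ZZ/3$ for type $2A_2$ and the second is $(\ZZ/2)^2$ for the forbidden four-group. This excludes those two groups. Types $A_1$ and $4A_1$ and the dihedral group are excluded by Propositions~\ref{P:model}, \ref{P:invariant} and~\ref{P:nilpotent}. These propositions also show that $\nu(\tilde B')>0$ over $\QQ$.

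There remains the dicyclic group, which is unique up to conjugacy. In the notation of Section~\ref{S:monomial} we may take $H_X=\langle n_*,(1324)\rangle$. It is normalized by $\iota=(13)(24)\kappa_0$. This odd involution fixes no plane, so it is conjugate to $\kappa$. We claim that $\iota$ preserves every $H_X$-orbit of planes and of nodes.

The four planes in $y_0=0$ form one orbit. Every other orbit contains a plane $(1;a,b)$. Its images under $(1324)$ and $\iota$ are $(3;a,-b)$ and $(3;-a,-b)$, which lie in one orbit of $\langle n_*\rangle$. The $18$ nodes in $y_0=0$ form orbits of the distinct lengths $2,4,12$. The orbits of the other nodes are the orbits of $(1324)$ on $N/\langle n_*\rangle$. In the basis $(1,-1,1,-1),(1,-1,-1,1)$ this permutation is a rotation of order $4$ and $\iota=\diag(-1,1)$. The claim follows.

So the $\Gamma$-invariant part of $H^2(\tilde B)$ is fixed by $\iota$, and by duality the same holds for $\Hev(\tilde B)$. The discriminant of the trace form for $\tilde X$ is therefore a specialization of that for $\tilde B'$, which is zero. Hence $\nu(\tilde X)>0=j(\tilde X)$, contradicting Proposition~\ref{P:invariant}.
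\end{proof}

\section{Rationality of the remaining twists}\label{S:param}

\subsection{The groups $H_6$, $H_{10}$ and $H_{18}$}
For $H_{18}$ the construction is Baker's, as used in \cite{BN} and \cite[\S2.3]{CC}.

\begin{prop}\label{P:odd}
If $H_X$ is contained in $H_6$, $H_{10}$ or $H_{18}$, then $X$ is rational over $k$.
\end{prop}
\begin{proof}
By \cite[\S4]{BN} there is an orbit of $2880$ triples of $j$-planes with the following property: sending a line that meets all three planes to its fourth point on $B$ is birational. One such triple is stable under $\kappa_0$, and its stabilizer in $W$ is $H_{18}$. A general such line is the intersection of three hyperplanes, one through each plane. So the three projections from the planes give an $H_{18}$-equivariant birational map $B\dashrightarrow(\PP^1)^3$. Hence $X$ is birational to $\Res_{L/k}\sC$, for a conic $\sC$ over a cubic \'etale algebra $L$. Over an extension of odd degree, $H_X$ becomes conjugate into $\langle\kappa_0\rangle$ and $X$ becomes $B$. So $\sC$ splits over such an extension, and hence over $L$.

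The groups $H_6$ and $H_{10}$ are conjugate into $G_{60}\times\langle\kappa\rangle$. For $H_{10}$ this follows from its uniqueness. For $H_6$, write $sz=(st)(tz)$ and conjugate the reflection $tz$ to $\kappa$. Then $m$ and $st$ become even permutations in $S_6$, with $m$ a product of two $3$-cycles, and such a copy of $S_3$ lies in a conjugate of $G_{60}$.

By Lemma~\ref{L:dP5}, $X$ is birational to a conic bundle over a quintic del Pezzo surface, and such a surface is always rational \cite{SD}. In both groups an involution has the form $(ij)(kl)\kappa$. It fixes the planes of $Q_I$ and $Q_{I^c}$ whenever $i,j\in I$ and $k,l\notin I$. Some of these planes are sections, and their orbits have odd length. So the generic conic has a point of odd degree, and is a projective line.
\end{proof}

\subsection{Two specialization lemmas}
We use the specialization of birational types of Kontsevich and Tschinkel \cite{KT}. Suppose a smooth proper variety over $k((t))$ has a regular proper model whose special fiber has strict normal crossings, with components $D_i$. Then
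\begin{equation}\label{E:volume}
\sum_{I\neq\emptyset}(-1)^{|I|-1}\Bigl[\bigcap_{i\in I}D_i\times\PP^{|I|-1}\Bigr],
\end{equation}
taken in the free Abelian group on birational classes of integral $k$-varieties, depends only on the birational class of the variety. In particular, rationality specializes in smooth proper families. Hassett and Tschinkel \cite{HT} use this to remove genericity assumptions, as we do next.

Call $G\subset W$ \emph{good} if every twist with $H_X\subset G$ and $\tilde X(k)\neq\emptyset$ is rational.

\begin{lemma}\label{L:generic}
For every $G\subset W$ there is a twist $X_0$ over a field $k_0$, with $H_{X_0}=G$, such that $G$ is good if and only if $X_0$ is rational over $k_0(X_0)$.
\end{lemma}
\begin{proof}
Let $U$ be the locus where $G$ acts freely in its regular representation over $\QQ$. Then
$(U\times\tilde B_E)/G\to(U\times\Spec E)/G$
is a smooth projective family over a smooth irreducible base. Let $\tilde X_0$ be its generic fiber. By Hilbert's Theorem~90, every $\tilde X$ with $H_X\subset G$ is the fiber over a $k$-point of the base. Now pull the family back to its own total space. The generic fiber becomes $\tilde X_0$ over $k_0(X_0)$, and every such $\tilde X$ with a $k$-point still occurs as a fiber. So the lemma follows by specialization.
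\end{proof}

Since $k_0$ is algebraically closed in $k_0(X_0)$, to prove that $G$ is good we may assume that $H_X=G$ and that $X$ has a $k$-point in general position.

\begin{lemma}\label{L:smoothing}
Let $V$ be a Fano threefold over $k$ with terminal Gorenstein singularities. Suppose that $V$ has a $k$-point but no singular $k$-point. Suppose also that either
\begin{enumerate}
\item $(-K_V)^3=28$ and $(\Pic V_{\kbar})^\Gamma$ has rank $1$, or
\item $(-K_V)^3=12$ and $\Pic V_{\kbar}$ has rank $1$.
\end{enumerate}
Then $V$ is rational over $k$.
\end{lemma}
\begin{proof}
By Namikawa \cite{Namikawa}, the deformations of $V$ are unobstructed and the general one is smooth. A general arc in the versal deformation space gives a smoothing over $k[[t]]$. Its generic fiber $V_t$ is a smooth Fano threefold of the same degree. By Jahnke and Radloff \cite{JR}, lifting line bundles identifies the geometric Picard groups of $V$ and $V_t$, and this is compatible with the Galois actions.

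In case (1), the classification \cite[Theorem~1.2]{ProG} shows that $V_t$ is a form of the blow-up of a quadric along a rational normal quartic curve. In case (2), it is a prime Fano threefold of genus $7$. Kuznetsov and Prokhorov prove that threefolds of either kind are rational as soon as they have a rational point, see \cite{KP2} and \cite{KP1} respectively. By Hensel's lemma $V_t$ has one.

Resolve the model, without changing it outside the singular points of $V$. Then \eqref{E:volume} equals $[\PP^3]$. Every term other than $[V]$ lies over a singular point, so its function field contains a proper finite extension of $k$. Such terms cannot cancel $[V]$, and therefore $[V]=[\PP^3]$.
\end{proof}

\subsection{A quadric}
Consider the following semilinear involutions of \eqref{E:dP4}, both of which send $\zeta$ to $\zeta^2$:
\[\gamma_1\colon(w_0,w_1,w_2,u,v)\mapsto(w_0,-w_1,-w_2,v,u),\qquad
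\gamma_2\colon(w_0,w_1,w_2,u,v)\mapsto(w_0,w_2,w_1,u,-v).\]
They generate a dihedral group $G_8'$ of order $8$ whose even part is cyclic. Its central involution $\gamma_0$ changes the signs of $u$ and $v$.

\begin{prop}\label{P:quadric}
The group $G_8'$ is good.
\end{prop}
\begin{proof}
Put $\theta=6\sqrt{-3}$ and $\lambda=(l_0+\theta uv)/(l_2+9v^2)$. Then $\gamma_1\lambda=1/\lambda$ and $\gamma_2\lambda=\lambda$. By \eqref{E:dP4}, the generic fiber of $\lambda$ is the base locus of the pencil of quadrics
\[q_{\lambda,\mu}=\sum_{j=0}^2(1-\lambda\zeta^{-j})(1-\mu\zeta^j)w_j^2-9\mu u^2+\theta(1-\lambda\mu)uv-9\lambda v^2,\]
with parameter $\mu$. The determinant is proportional to $(1-\lambda^3)(1-\mu^3)(1+\lambda\mu+\lambda^2\mu^2)$, so this fiber is a smooth quartic del Pezzo surface. The two cones with $\mu=\zeta^{\pm1}$ are interchanged by $\gamma_2$ and preserved by $\langle\gamma_0,\gamma_1\rangle$. Let $k'/k$ be the quadratic extension corresponding to this subgroup.

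As a form in $w_0,w_1,u,v$, the quadric $q_{\lambda,\zeta}$ has determinant proportional to $(\lambda-1)^2(\lambda-\zeta)^2$. So its rulings are defined over $\kbar(\lambda)$, and we can read off the action on them at $\lambda=\zeta^2$. There the quadric is $w_0^2+w_1^2-3(\zeta^2u)^2-3(\zeta v)^2$. This form has square discriminant, and $\gamma_0,\gamma_1$ act on the coordinates $w_0,w_1,\zeta^2u,\zeta v$ with determinant $1$. Hence they preserve each ruling.

The base of the twisted fibration has the $k$-point $\lambda=1$. Choose a coordinate $\tau$ over $k$ with its pole there. Then $\lambda=\zeta$ corresponds to some $\tau=a\in k'\setminus k$. One ruling of $q_{\lambda,\zeta}$ is parametrized by a conic $\sC$ over $k'(\tau)$, with good reduction outside $\tau=a,\infty$. This ruling and its conjugate come from different cones, so they cut out pencils of conics with intersection number $1$ on the del Pezzo surface. The surface is therefore birational to $\Res_{k'(\tau)/k(\tau)}\sC$.

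The general $k$-point of $X$ shows that $\sC$ splits at some $\tau_0\in k$. By Faddeev's exact sequence, the Brauer class of $\sC$ is $(\delta,(\tau-a)/(\tau_0-a))$ for some $\delta\in k'^\times$. So $X$ is birational to the variety of pairs $(x,y)\in\Res_{k'/k}\mathbb{A}^2$ with
\[a+(\tau_0-a)(x^2-\delta y^2)\in k.\]
This is a smooth affine quadric threefold containing the point $(1,0)$, so it is rational.
\end{proof}

\subsection{Contracting planes}

\begin{lemma}\label{L:contract}
Let $D$ be a $\Gamma$-stable sum of distinct $j$-planes on $X$. Suppose its adjacency graph is a disjoint union of paths with at least $3$ vertices and cycles of length at least $5$. Let $Y=\Proj_X\bigoplus_{n\geq0}\sO_X(nD)$. Then $h+D$ defines a birational morphism $\varphi\colon Y\to V$ with exceptional locus $D$, and the following hold.
\begin{enumerate}
\item $V$ is a Fano threefold with terminal Gorenstein singularities. We have $\varphi^*(-K_V)=h+D$ and $(-K_V)^3=(h+D,h+D)$.
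\item The planes at the ends of the paths map to distinct points, and the other planes of $D$ map to curves of anticanonical degree $1$.
\item Away from those points, $V$ is smooth along $\varphi(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The construction is canonical, so we may work over $\kbar$. The map $Y\to X$ is a small resolution of the nodes where $D$ is not Cartier. We have $-K_Y=h$, and $h+\epsilon D$ is ample for small $\epsilon>0$.

Two adjacent planes form a quadric $J+J'=\{l=q=0\}$, and we can write $f=lg+qq'$. The rational section $q'/l$ of $\sO(1)$ has poles exactly along $J+J'$. Since every plane of $D$ has a neighbor in $D$, the system $|h+D|$ has no fixed components. If $h+D$ were not nef, there would be an extremal ray $R$ with $(h+tD)\cdot R=0$ for some $0<t<1$, and with $h\cdot R>0$. A terminal Gorenstein threefold has no small $K$-negative contraction \cite{Benveniste}. So the curves of $R$ would cover a divisor, which would be a fixed component.

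Thus $h+D$ is nef and big. By the base point free theorem it is the pull-back of an ample Cartier divisor under a birational morphism $\varphi$. Since $h+\epsilon D$ is ample, all contracted curves lie in $D$.

A general line in a plane $J\subset D$ has degree $(h+D,J)$ with respect to $h+D$. This is $0$ for the end of a path, which is therefore contracted to a point. Otherwise it is $1$, and the two neighbors of $J$ meet in a node on $J$. No further plane of $D$ passes through this node, because the graph has no squares. So $D$ and $J$ have opposite local classes there. Hence the exceptional curve over the node lies in the strict transform of $J$, and has degree $1$ on $D$. The lines in $J$ through the node are then contracted, and $J$ maps to a curve of degree $1$.

So $D$ is exceptional and $K_Y=\varphi^*K_V+D$. Together with $(h+D)^2\cdot D=0$ this gives (1). By Kawamata--Viehweg vanishing, sections of $n(h+D)$ on $\Sigma$ extend to $Y$. So $\varphi(\Sigma)$ is obtained from $\Sigma$ by contracting just the disjoint lines cut out by the ends of the paths. It is a Cartier divisor on $V$ and contains $\varphi(D)$. This gives (3) and the rest of (2).
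\end{proof}

In the monomial model, let $G_{24}=\langle n_*,(12)\kappa_0,(13)(24)\rangle$. This group has order $24$.

\begin{prop}\label{P:28}
The group $G_{24}$ is good.
\end{prop}
\begin{proof}
There are four orbits of planes. Those in $y_0=0$ add up to $h$, and those with $b=0$ add up to $3h$. A third orbit is
\[D=\sum_{a\in\FF_3}\bigl((1;a,1)+(2;a,-1)+(3;a,1)+(4;a,-1)\bigr).\]
Since all planes add up to $10h$ in $\Cl X_{\kbar}\otimes\QQ$, the invariant part of this space is spanned by $h$ and $D$.

Abbreviate the planes of $D$ to $(i;a)$. By Section~\ref{S:monomial}, the adjacent pairs are $(i;a),(j;a')$ with $i\leq2<j$ and $a+a'=(-1)^{i+j}$. We obtain the path
\[(1;a),\ (3;1-a),\ (2;a+1),\ (4;-a),\ (1;a-1),\]
so the graph is a cycle of length $12$. Lemma~\ref{L:contract} gives a Fano threefold $V$ of degree $4+24+0=28$, whose invariant Picard group has rank $1$. It is smooth along $\varphi(D)$, so a singular $k$-point would be a node fixed by $G_{24}$. The nodes fixed by $n_*$ are supported on $y_1,y_2$ or on $y_3,y_4$, and $(13)(24)$ fixes none of them. By the Lang--Nishimura lemma $V(k)\neq\emptyset$, and Lemma~\ref{L:smoothing}(1) applies.
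\end{proof}

In the symmetric model, let $G_8=\langle(12)\kappa,(13)(24)\rangle$. It is dihedral of order $8$, and its even part is a four-group.

\begin{prop}\label{P:12}
The group $G_8$ is good.
\end{prop}
\begin{proof}
Let $D$ be the $G_8$-stable divisor formed by the two paths
\[[123],\ [125],\ [215],\ [214]\qquad\text{and}\qquad[134],\ [345],\ [435],\ [243].\]
Lemma~\ref{L:contract} gives $\varphi\colon Y\to V$, with $V$ of degree $4+16-4=16$. The four ends form one orbit, and the only node fixed by $G_8$ is $e_5-e_6$, which lies on $D$. So $V$ has no singular $k$-point. The nodes
\[p_\pm=(1:1:\zeta^{\pm1}:\zeta^{\pm1}:\zeta^{\mp1}:\zeta^{\mp1})\]
form an orbit outside $D$. Let $V_1\to V$ be their blow-up. Then $(-K_{V_1})^3=12$. We show that the anticanonical model $V_2$ of $V_1$ satisfies Lemma~\ref{L:smoothing}(2).

\emph{The anticanonical map.} Projection from the line $p_+p_-$ is given by $w=(w_0:w_1:w_2)$. By \eqref{E:elliptic} this line meets $X$ only in $p_\pm$, and lies in neither tangent cone. So $w$ defines a subsystem of $|-K_{V_1}|$ with base locus $\varphi(D)$. The curves in this locus have degree $1$, so $-K_{V_1}$ is nef and big. A curve that is contracted in $V_2$ is disjoint from $\varphi(D)$, and comes from a component of one of the plane quartics \eqref{E:elliptic} with $w$ fixed.

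Such a quartic meets every plane of $D$. If it is integral, it contains at most one node besides $p_\pm$, and no node lies on all planes of $D$. So it meets $D$ in a smooth point of $X$ and is not contracted. Solving \eqref{E:elliptic} for $v^2$ shows that the quartic is integral unless $w$ lies on one of the four lines $w_0\pm w_1\pm w_2=0$, or is one of the four points $(1:\pm1:\pm1)$ where $l_1=l_2=0$.

Over the four lines, the components are lines through $p_\pm$ in planes that have one index in each of $\{1,2\},\{3,4\},\{5,6\}$. Each of these planes is adjacent to an end of $D$, so a general such line is not contracted. Hence $V_1\to V_2$ is small, and $V_2$ is a terminal Gorenstein Fano threefold of degree $12$. The group $G_8$ permutes both the four lines and the four points transitively, and the lines are not concurrent. So their union contains no $k$-point, and no connected union of contracted curves is $\Gamma$-stable. It follows that $V_2$ has no singular $k$-point.

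\emph{The Picard group of $V_1$.} We work over $\kbar$. The orbit of $[136]$ consists of the eight planes $[ij6]$ and $[ji6]$ with $i\in\{1,2\}$ and $j\in\{3,4\}$. Suppose a combination $L=\sum a_JJ$ of these is $\QQ$-Cartier on $V\setminus\{p_\pm\}$. At the node $e_2-e_4$ we find $a_{136}=a_{316}$. Write $\varphi^*L=L+\sum_{J\subset D}a_JJ$. Of the $16$ planes in this sum, only $[134],[345],[136]$ contain the node $(1:\zeta:\zeta:\zeta^2:1:\zeta^2)$, and only $[134],[345],[416]$ contain the node $(1:\zeta^2:\zeta:\zeta^2:1:\zeta)$. As $D$ is Cartier there, these remain nodes of $Y$. Since $\varphi^*L$ is $\QQ$-Cartier at both, we get
\[a_{136}=a_{134}-a_{345}=a_{416}.\]
The planes $[316]$ and $[416]$ are the images of $[136]$ under $(13)(24)$ and $(34)\kappa$, which generate $G_8$. By symmetry, all coefficients of $L$ are equal.

In particular the eight planes are independent in $\Cl V\otimes\QQ$, which has dimension $16-8$. So they form a basis, and the classes that are $\QQ$-Cartier outside $p_\pm$ form a group of rank $1$. Therefore $\Pic V_1$ has rank $3$.

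\emph{The Picard group of $V_2$.} The plane $[136]$ contains $p_+$ and $e_2-e_5$. Its only neighbor in $D$ is $[134]$, which is also the only plane of $D$ through $e_2-e_5$. So on $Y$, both a general line of $[136]$ and the exceptional curve over $e_2-e_5$ have degree $1$ on $D$, and the latter lies in the strict transform of $[136]$. Let $C$ be the strict transform of the line joining the two nodes. Then $D\cdot C\leq0$, and equality holds because $C\not\subset D$. Thus $C$ is contracted in $V_2$. It passes through $p_+$ but not through $p_-$, and for its image under $(13)(24)$ it is the other way round. These two curves are numerically independent on $V_1$, so $\Pic V_2$ has rank $1$.

Since $V_2(k)\neq\emptyset$ by the Lang--Nishimura lemma, Lemma~\ref{L:smoothing}(2) applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Theorem~\ref{T:irrational} shows that (a) implies (b), and Proposition~\ref{P:groups} shows that (b) implies (c). Proposition~\ref{P:odd} gives the final assertion, as well as the implication from (c) to (a) for $H_6$, $H_{10}$ and $H_{18}$.

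It remains to identify the good groups $G_8,G_8',G_{24}$ with $H_8,H_8',H_{24}$. By Lemma~\ref{L:generic} and Theorem~\ref{T:irrational}, a good group has no forbidden subgroup, so it is conjugate into one of the six groups. Hence $G_{24}$ is conjugate to $H_{24}$. The candidates of order $8$ are $H_8$, $H_8'$ and $\langle sc,st\rangle$. Only $H_8'$ has a cyclic even part, so it is conjugate to $G_8'$. The elements of order $4$ in $G_8$ have type $A_3$ by Section~\ref{S:symmetric}, so they fix a $3$-dimensional subspace of the reflection representation, whereas $ct$ fixes only a line. So $G_8$ is conjugate to $H_8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:symmetric}]
The group $H_{B'}$ is trivial if $\zeta\in k$. Otherwise it is generated by $\kappa$, which has type $A_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:moduli}]
The variety $\sA_2(\bar\rho)$ is birational to the twist $X$ given by the projectivization of $\bar\rho$. It is unirational over $\QQ$ by \cite[Proposition~10.2.3]{BCGP}, see also \cite[\S1]{CC}. So $\tilde X(\QQ)\neq\emptyset$, and Theorem~\ref{T:main} applies.
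\end{proof}

\begin{remark}\label{R:points}
The condition on points in Theorem~\ref{T:main} is needed. Let $k=E((a))((b))$, and twist $B$ along $k(\sqrt a,\sqrt b)/k$ by the group $\langle(12)(34),(13)(24)\rangle\subset G_{24}$. A $k$-point of $\tilde X$ would specialize to an $E$-point of $\tilde B$ fixed by this group. The fixed points on $B$ are the node $(-1:1:1:1:1)$ and the points $(1\pm\sqrt{-2}:1:1:1:1)$. The latter are not defined over $E$. At the node, the group acts on the tangent space by four distinct characters, so it has no fixed point on the exceptional quadric. Hence $\tilde X(k)=\emptyset$.
\end{remark}

\end{document}
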